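\documentclass[10pt,a4paper]{amsart}
\usepackage{fullpage,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fq}{\mathfrak q}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\loc}{\mathrm{loc}}

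\title{Sen weights in families and non-density of classical points in deformation spaces for $\GL_2$ over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $\rb$ be an odd, absolutely irreducible, two-dimensional mod $p$ representation of $G_\Q$, and let $\fX$ be the rigid space of its deformations unramified outside a given finite set. The results of Gouv\^ea--Mazur \cite{GM} and B\"ockle \cite{Bo} show that, under mild hypotheses,
\medskip
\begin{center}
(dens) the classical points are Zariski-dense in every irreducible component of $\fX$.
\end{center}
\medskip
\noindent Chenevier \cite{Che} and Allen \cite{Al} extended this to many totally real fields in which $p$ splits completely.

Over a number field $K$ with a complex place, (dens) is expected to fail; see \cite[Sec. 1.1]{CM}. For example, let $K$ be imaginary quadratic with $p=v\bar v$. The Hodge--Tate weights of a cuspidal Bianchi eigenform have the same difference at $v$ and at $\bar v$, and one does not expect this equality to hold for the Sen weights on a whole component. It is not easy to rule out. The components have dimension at least $3$ once the determinant is fixed, and the equality does hold on the two-dimensional families obtained by base change from $\Q$. Calegari and Mazur obtained the following result in the nearly ordinary case.

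\begin{theorem}\cite{CM}
Let $K$ be imaginary quadratic, with $p$ split. For suitable nearly ordinary $\rb$ there is a set of primes $\Sigma$ such that the nearly ordinary deformation space unramified outside $\Sigma$ has a one-dimensional component with only finitely many points of parallel weight.
\end{theorem}

Childers \cite{Chi} extended the construction to other groups and fields, and Serban \cite{Ser} found explicit Bianchi families with finitely many classical points. Other counterexamples to density are given in \cite[Sec. 5]{Ca} and, for $\GL_1$, in \cite{Lo}. In rank two these works construct or compute particular components. They do not decide the question for an arbitrary component of a given deformation space.

In this paper we decide it for all components at once, over every number field that is not totally real, under standard hypotheses on $p$ and $\rb$. Let $K$ have degree $d$ and signature $(r_1,r_2)$, and let $K^+$ be its maximal totally real subfield. Let $p>\max(5,d)$ be a prime that splits completely in $K$, and let $\omega$ be the mod $p$ cyclotomic character. Let $S$ be a finite set of places containing those above $p$ and $\infty$, and let $k$ be a finite field of characteristic $p$. We fix $\rb\colon G_{K,S}\to\GL_2(k)$ and assume throughout that:
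\begin{itemize}
\item[(H1)] $\rb|_{G_{K(\zeta_p)}}$ is absolutely irreducible;
\item[(H2)] $\rb$ is odd at every real place;
\item[(H3)] for $v\mid p$, the semisimplification of $\rb|_{G_v}$ is not a twist of $1\oplus1$ or of $1\oplus\omega$.
\end{itemize}
We make no assumption of modularity, ordinarity or global unobstructedness.

Let $R$ be the universal deformation ring of $\rb$ with fixed determinant, and $\fX$ its rigid generic fibre. A \emph{family} is a quotient $A$ of $R$ that is a domain of characteristic zero. We write $\fX_A\subset\fX$ for its generic fibre. Relative Sen theory gives analytic functions $\Delta_v$ on $\fX$, for $v\mid p$, whose value at a point is the square of the difference of the two Sen weights at $v$. Let $s(A)$ be the dimension of the Zariski closure of the image of $(\Delta_v)_v\colon\fX_A\to\mathbb A^d$. In other words, $s(A)$ is the transcendence degree of the Sen weights of the family.

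\begin{theorem}\textnormal{(Theorem \ref{main})}
Every family $A$ satisfies $\dim\fX_A\le 2s(A)$.
\end{theorem}

\begin{theorem}\textnormal{(Theorem \ref{nondense})}
If the classical points are Zariski-dense in $\fX_A$, then $\dim\fX_A\le2[K^+:\Q]$. If $K$ is not totally real, the classical points are Zariski-dense in no irreducible component of $\fX$.
\end{theorem}

\noindent The number $2[K^+:\Q]$ is the dimension expected for base change from $K^+$, and both inequalities can be equalities (Remark \ref{sharp}). When $K$ has one complex place we also find that the $d$ functions $\Delta_v$ are algebraically independent on every component.

The proof turns relations between Sen weights into relations between Casimir operators. We use the $p$-adic Langlands correspondence for $\GL_2(\Q_p)$, in the form given by Pa\v sk\=unas, to attach to $A$ a module over the Iwasawa algebra of $\SL_2(\Z_p)^d$. This module is finitely generated, by a global finiteness theorem that we prove by the method of Allen--Calegari \cite{AC}. Its dimension is at least $d+\dim\fX_A$. By an argument of Dospinescu--Pa\v sk\=unas--Schraen \cite{DPS1}, the Casimir operators act on its analytic completion as the functions $\Delta_v$. We show that this bounds its dimension by $d+2s(A)$ (Theorem \ref{casimir}).

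The comparison of Krull dimensions with dimensions of Iwasawa modules appears in \cite{GN}. The use of the Casimir operator to bound the latter is due to Ardakov--Wadsley \cite{AW} and to Dospinescu--Pa\v sk\=unas--Schraen \cite{DPS2}. We do not claim as new the case $s=0$ of Theorem \ref{casimir}, that of an infinitesimal character; we understand that R. Sorgdrager has treated it for $\GL_2$.

Density is always meant in the rigid analytic sense, as in \cite{Che}. We do not address density in the scheme $\Spec R$. Nor do we prove the conjecture of \cite{CM} that classical families arise from base change or complex multiplication.

\bigskip

\section{Deformation spaces and Sen weights}

\subsection{The global deformation space}

Let $E$ be a finite extension of $\Q_p$ with integers $\cO$, uniformizer $\varpi$ and residue field $k$. Our statements are insensitive to finite extensions of $E$, which we make without comment. We write $\varepsilon$ for the cyclotomic character. Since $p$ is odd, twisting identifies the deformation rings attached to two choices of determinant, both locally and globally. This identification is the identity modulo $\varpi$ and preserves differences of Sen weights.

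\begin{lemma}\label{lower}
The irreducible components of $\fX$ are the spaces $\fX_{R/\fq}$, where $\fq$ is a minimal prime of $R$ not containing $p$. Each of them has dimension at least $2d-r_2$.
\end{lemma}

\begin{proof}
The first assertion follows from \cite[Th. 2.3.1]{Co}. Put $h^i=\dim H^i(G_{K,S},\mathrm{ad}^0\rb)$. The ring $R$ is the quotient of a power series ring over $\cO$ in $h^1$ variables by at most $h^2$ relations \cite{Ma}. By (H1), (H2) and the Euler characteristic formula, $h^1-h^2=2r_1+3r_2=2d-r_2$.
\end{proof}

\subsection{The local deformation spaces}

Let $v\mid p$, so that $G_v=G_{\Q_p}$. If $\rb|_{G_v}$ is irreducible, put $\rb_v'=\rb|_{G_v}$. Otherwise let $\rb'_v$ be a non-split extension with the same semisimplification. Let $R_v$ be the universal deformation ring of $\rb'_v$ with fixed determinant. By (H3) it is a power series ring over $\cO$ in three variables, and it is also the deformation ring of the pseudo-character $\operatorname{tr}\rb|_{G_v}$ \cite{Pa1}. Hence there is a homomorphism
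$$R_\loc:=\widehat{\bigotimes}_{v\mid p}R_v\longrightarrow R.$$
We denote the generic fibres of $R_v$ and $R_\loc$ by $\fX_v$ and $\fX_\loc$.

By \cite{Sen1} and \cite{Sen2}, the coefficients of the Sen polynomial are analytic functions on $\fX_v$. Let $\Delta_v\in\cO(\fX_v)$ be its discriminant. The Sen polynomial depends only on the semisimplification, so $\Delta_v$ pulls back to the function on $\fX$ defined in the introduction.

We will use the following fact twice. Let $\fa$ be a radical ideal of a power series ring over $\cO$. An analytic function on the open polydisc that vanishes at all the points of the locus of $\fa$ lies in the ideal generated by $\fa$. This holds because the locus is reduced and the polydisc is a Stein space.

\subsection{The crystalline locus modulo $p$}

For an integer $g\ge1$, let $R_v^{(g)}$ be the reduced $\cO$-flat quotient of $R_v$ whose $\overline\Q_p$-points are the twists of crystalline representations with Hodge--Tate weights $\{0,g\}$. The determinant leaves at most two possibilities for the twisting character on inertia. Up to twist, $\Spec R_v^{(g)}$ is therefore the union of at most two crystalline deformation spaces. We set
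$$Y_v=\bigcup_{g=1}^p\Spec R_v^{(g)}/\varpi\ \subset\Spec R_v,$$
and we let $Y\subset\Spec R_\loc$ be the intersection of the inverse images of the $Y_v$. We refer to \cite[Sec. 1.4]{BLGGT} for potentially diagonalizable representations.

\begin{lemma}\label{lift}
Let $A$ be a quotient of $R/\varpi$ that is a domain, and let $\rho_A$ be the corresponding representation. Suppose that $\Spec A$ maps into $Y_v$. Then there are a power series ring $B_v$ over $\cO$, a surjection $B_v\to A$ and a lift $\rho_{B_v}\colon G_v\to\GL_2(B_v)$ of $\rho_A|_{G_v}$ with the following properties. All the $\overline\Q_p$-specializations of $\rho_{B_v}$ are crystalline, with the same two distinct Hodge--Tate weights, and one of them is potentially diagonalizable.
\end{lemma}

\begin{proof}
We can make $B_v\to A$ surjective by adding variables, so it suffices to lift a conjugate of $\rho_A|_{G_v}$. Every character $G_v\to k^\times$ has a crystalline lift, so we may also twist by such characters.

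Suppose that $\rb|_{G_v}$ is irreducible. For $1\le g\le p$, a nonzero crystalline deformation ring with weights $\{0,g\}$ and fixed determinant is a power series ring in one variable; see \cite{BLZ} and \cite[Sec. 6]{Pa2}. It contains the point where the trace of the crystalline Frobenius is zero. This point is induced from a character, hence potentially diagonalizable. As $A$ is a domain, a twist of $\rho_A|_{G_v}$ comes from one of these rings.

Suppose that $\rb|_{G_v}$ is reducible. An irreducible crystalline representation with weights $\{0,g\}$, $g\le p$, has irreducible reduction \cite{BLZ}. Hence the pseudo-character is reducible on $R_v^{(g)}$, and
$$\operatorname{tr}\rho_A|_{G_v}=\theta_1+\theta_2$$
for characters $\theta_i$ that are powers of $\omega$ on inertia. Choose a basis that diagonalizes an element of $G_v$ with residually distinct eigenvalues. Reducibility of the trace says that the product of any upper right entry and any lower left entry is zero. Since $A$ is a domain, $\rho_A|_{G_v}$ is triangular, say an extension of $\theta_2$ by $\theta_1$.

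Over $B_0=\cO[[x_1,x_2]]$, lift $\theta_i$ to an unramified twist $\tilde\theta_i$ of $\varepsilon^{m_i}$, with $m_1\ge m_2+2$. By (H3) the residual character of $\eta=\tilde\theta_1/\tilde\theta_2$ has no $H^0$ and no $H^2$. So $H^1(G_v,B_0(\eta))$ is free of rank one and commutes with base change, and our extension lifts to $B_0[[x_3]]$. Its specializations are crystalline because $m_1-m_2\ge2$. They are potentially diagonalizable by \cite[Lemma 1.4.3]{BLGGT}.
\end{proof}

\bigskip

\section{A finiteness theorem}

In this section we show that $\Spec R$ meets $Y$ only at its closed point. As in \cite{AC}, we pass to a self-dual representation to which automorphy lifting theorems apply.

\subsection{Induction to a totally real field}

\begin{lemma}\label{induce}
There are a totally real field $F$, linearly disjoint from $K$, and a character $\psi\colon G_{KF}\to k^\times$ with the following properties. The determinant of $\rb\otimes\psi$ is $\omega^{-1}$, and $\bar r=\Ind_{G_{KF}}^{G_F}(\rb\otimes\psi)$ is absolutely irreducible on $G_{F(\zeta_p)}$.
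\end{lemma}

\begin{proof}
The obstruction to a square root of $(\omega\det\rb)^{-1}$ lies in $\mathrm{Br}(K)[2]$. By (H2) it is trivial at the real places. Let $N$ be the Galois closure of the field cut out by $\rb$ and $\omega$. By \cite[Lemma 4.1.2]{CHT} there is a totally real field $F$, linearly disjoint from $N$, such that $KF/K$ has even local degrees wherever the obstruction is nontrivial. Then a square root $\psi_0$ exists on $G_{KF}$.

Choose a prime $\fq\nmid 2p$ of $F$, totally split in $KF$, above which $\rb$ and $\psi_0$ are unramified. Let $\psi$ be the product of $\psi_0$ and a quadratic character ramified at exactly one place above $\fq$.

The space of $\bar r$ is a direct sum of $d$ planes. The group $G_{F(\zeta_p)}$ permutes them transitively, because $p$ is unramified in $K$. It contains an element of inertia at $\fq$ that acts by $-1$ on one plane and trivially on the others. Hence the algebra that it generates contains the projectors onto all the planes. The stabilizer of a plane acts absolutely irreducibly on it by (H1), and the lemma follows.
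\end{proof}

Put $n=2d$. The representation $\bar r$ takes values in $\GSp_n(k)$ and has multiplier $\omega^{-1}$. Let $\Sigma$ be a finite set of finite places of $F$. We require it to contain the places ramified in $KF$ and all places whose residue characteristic is that of a place in $S$ or of a place where $\psi$ ramifies. Choose a CM quadratic extension $F_1/F$ in which $\Sigma$ splits, linearly disjoint from the field cut out by $\bar r$ and $\omega$. By \cite[Sec. 1.1]{BLGGT}, a $\GSp_n$-valued representation of $G_F$ gives a polarized (that is, $\mathcal G_n$-valued) representation relative to $F_1/F$, with the same multiplier.

\subsection{Polarized deformation rings}

For $u\in\Sigma$ prime to $p$, choose a geometrically irreducible component $\mathcal C_u$ of the generic fibre of the $\GL_n$-lifting ring of $\bar r|_{G_u}$. For $u\mid p$, choose such a component of a crystalline lifting ring with distinct Hodge--Tate weights, and suppose that it contains a potentially diagonalizable point. Since $u$ splits in $F_1$, no self-duality is imposed on these local liftings. Let $R_{\mathcal C}$ be the ring of polarized deformations of $\bar r$ with multiplier $\varepsilon^{-1}$, unramified outside $\Sigma$, that lie on the closure of $\mathcal C_u$ for each $u\in\Sigma$. The next result is a known consequence of \cite{BLGGT}; see also \cite[Sec. 5]{Al}.

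\begin{proposition}\label{polarized}
The ring $R_{\mathcal C}$ is finite over $\cO$.
\end{proposition}

\begin{proof}
Since $p>d$, the elements of $p$-power order in the image of $\bar r$ preserve each of the $d$ planes. The irreducible constituents under the group that they generate thus have dimension at most $2$, and $p\ge2(2+1)$. Also $\zeta_p\notin F_1$, and $\bar r$ is absolutely irreducible on $G_{F_1(\zeta_p)}$. These are the residual hypotheses of the results of \cite{BLGGT} that we now use. In particular $\bar r(G_{F_1(\zeta_p)})$ is adequate.

By \cite[Th. 4.3.1]{BLGGT}, $R_{\mathcal C}$ has a $\overline\Q_p$-point $r'$. By \cite[Th. 4.5.1]{BLGGT}, $r'$ becomes automorphic, of level prime to $p$, over a CM extension $F_2/F_1$ linearly disjoint from the field cut out by $\bar r$ and $\omega$. Restriction to a place of $F_2$ maps each $\mathcal C_u$ into a component that contains the restriction of $r'$. The polarized deformation ring over $F_2$ defined by these components is finite over $\cO$ by Thorne's theorem \cite[Th. 2.3.2]{BLGGT}. Finally $R_{\mathcal C}$ is finite over that ring by \cite[Lemma 1.2.3]{BLGGT}.
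\end{proof}

\begin{proposition}\label{finite}
The inverse image of $Y$ in $\Spec R$ consists of the closed point. In particular $R$ is finite over $R_\loc$.
\end{proposition}

\begin{proof}
Let $A$ be a quotient of $R$ that is a domain and such that $\Spec A$ maps into $Y$. Then $A$ has characteristic $p$, and we must show that $A=k$. Put
$$r_A=\Ind_{G_{KF}}^{G_F}(\rho_A\otimes\psi)\colon G_F\to\GSp_n(A).$$
We look for components $\mathcal C_u$ whose closures contain $r_A|_{G_u}$. For $u\nmid p$ such a component exists, because $A$ is a domain and the lifting ring is $\cO$-flat \cite[Th. 2.5]{Sh}.

Let $u\mid p$. Since $p$ splits completely in $K$,
$$r_A|_{G_u}\cong\bigoplus_{v\mid p}(\rho_A|_{G_v})|_{G_u}\otimes\psi_{v,u}$$
for some characters $\psi_{v,u}\colon G_u\to k^\times$. Let $B$ be the completed tensor product of the rings $B_v$ of Lemma \ref{lift}. Choose crystalline lifts $\tilde\psi_{v,u}$ and integers $N_v$, and form the representation
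$$\bigoplus_{v\mid p}\rho_{B_v}|_{G_u}\otimes\tilde\psi_{v,u}\,\varepsilon^{(p-1)N_v}$$
over $B$. As $A$ has characteristic $p$ and $B\to A$ is surjective, a conjugate of this representation lifts $r_A|_{G_u}$, whatever the $N_v$ are. Choose them so that the Hodge--Tate weights are distinct. All the specializations are then crystalline with the same distinct weights, and one of them is potentially diagonalizable. Since $B$ is a power series ring, they lie on a single component $\mathcal C_u$.

We obtain a homomorphism $R_{\mathcal C}\to A$. By Proposition \ref{polarized} its image is $k$. Hence $r_A$ has finite image, and so does $\rho_A$. The traces of $\rho_A$ are then algebraic over $k$, so they lie in $k$. They generate $A$ topologically, so $A=k$. The last assertion follows from Nakayama's lemma.
\end{proof}

\bigskip

\section{Casimir operators and the dimension of Iwasawa modules}

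Put $U=\SL_2(\Z_p)$ and let $e,f,h$ be the standard basis of $\mathfrak{sl}_2$. The element
$$C=h^2+2ef+2fe+1$$
acts on $\Sym^j$ by $(j+1)^2$. For a compact $p$-adic Lie group $\Gamma$, let $D(\Gamma)$ be the algebra of $E$-valued locally analytic distributions. For a finitely generated $\cO[[\Gamma]]$-module $M$, put $M^\an=D(\Gamma)\otimes_{\cO[[\Gamma]]}M$. This space does not change when $\Gamma$ is replaced by an open subgroup. The copies $C_1,\dots,C_d$ of $C$ are central in $D(U^d)$.

The \emph{dimension} of a finitely generated $k[[\Gamma]]$-module is $\dim\Gamma$ minus its grade. We recall its properties from \cite[Sec. 5]{AB}. It may be computed over any open subgroup $H$. If $k[[H]]$ carries a complete filtration whose graded ring is a polynomial ring, it is the Krull dimension of the graded module of any good filtration. Multiplicities are additive in exact sequences, so an injective endomorphism of a nonzero module has a cokernel of smaller dimension.

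\subsection{A family of norms}

Let $n_1,\dots,n_d\ge2$ be integers and put $H=\prod_v\exp(p^{n_v}\mathfrak{sl}_2(\Z_p))\subset U^d$. In the factor of index $v$ we take the generators
$$g_{v,1}=\exp(p^{n_v}e),\qquad g_{v,2}=\exp(p^{n_v}f),\qquad g_{v,3}=\exp(p^{n_v}h).$$
We give them the slightly unequal weights
$$w_1=1-\delta,\qquad w_2=1+2\delta,\qquad w_3=1,\qquad\text{where }\delta=\frac1{2p}.$$
We have $\frac1{p-1}<w_i<\frac p{p-1}$ and $\frac p{p-1}<w_i+w_j<2+\min_l w_l$, and the Lie lattice $L$ of $H$ satisfies $[L,L]\subset p^2L$. So these weights define a saturated $p$-valuation on $H$ that satisfies the hypothesis (HYP) of \cite[Sec. 4]{ST}.

Put $b_{v,i}=g_{v,i}-1$, and let $w(\alpha)$ be the weight of the ordered monomial $b^\alpha$. The weights filter $k[[H]]$, and the graded ring is the polynomial ring $k[X]$ on the symbols $X_{v,i}$ of the $b_{v,i}$. Normalize $\val(p)=1$. For a rational number $0<t<1$, define on $D(H)$
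$$\val_t\Big(\sum a_\alpha b^\alpha\Big)=\min_\alpha\big(\val(a_\alpha)+t\,w(\alpha)\big),$$
and let $D_t$ be the completion. By \cite[Th. 4.5]{ST}, $\val_t$ is a valuation and $\gr D_t$ is the commutative ring $k[\varpi^{\pm1}][X]$.

\begin{lemma}\label{graded}
Let $M$ be a finitely generated $\cO[[H]]$-module without $\varpi$-torsion, and give $M/\varpi$ a good filtration. For all sufficiently small $t$, the module $D_t\otimes_{\cO[[H]]}M$ has a good filtration with graded module $\gr(M/\varpi)\otimes_kk[\varpi^{\pm1}]$.
\end{lemma}

\begin{proof}
Choose an exact sequence
$$\overline F_2\to\overline F_1\to\overline F_0\to M/\varpi\to0$$
of filtered modules, with the $\overline F_i$ filtered free of finite rank, whose associated graded sequence is exact. Since $M$ has no $\varpi$-torsion, it lifts to an exact sequence $F_2\to F_1\to F_0\to M\to0$ with the $F_i$ free over $\cO[[H]]$. Filter $D_t\otimes F_i$ by multiplying the degrees of the basis vectors by $t$.

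Let $x=\sum a_\alpha b^\alpha$ be an entry of one of the two matrices, and let $c$ be the difference of the degrees of the corresponding basis vectors. A term of $x$ with $a_\alpha$ a unit has $w(\alpha)\ge c$. Every other term has $\val_t\ge\val(\varpi)$, which exceeds $tc$ for small $t$. So the component of $x$ in degree $tc$ is the component of $x\bmod\varpi$ in degree $c$. There are finitely many entries. Hence, for small $t$, the graded complex of $D_t\otimes F_\bullet$ is $\gr\overline F_\bullet\otimes k[\varpi^{\pm1}]$, and it is exact at the middle term.

It follows that $D_t\otimes F_1\to D_t\otimes F_0$ is strict. Indeed, if an element has smaller degree than its image, we can raise its degree by subtracting an element of the image of $D_t\otimes F_2$. The degrees form a discrete set, so this process ends. The graded module of the cokernel is therefore the cokernel of the graded map.
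\end{proof}

\subsection{Two symbols of the Casimir operator}

The graded module of Lemma \ref{graded} does not depend on $t$. By contrast, the symbol of the Casimir operator keeps changing as $t$ tends to $0$.

\begin{lemma}\label{symbols}
Let $j$ be a large integer. Up to a unit of $k[\varpi^{\pm1}]$, the symbol of $C_v$ in $\gr D_t$ is
$$X_{v,3}^{2p^j}\quad\text{if }t=p^{-j},\qquad\qquad X_{v,1}^{p^{j+1}}X_{v,2}^{p^j}\quad\text{if }t=\frac{p^{-j}}{p-1}.$$
In each case $\val_t(C_v)=c-2j-2n_v$, with $c$ independent of $j$ and $v$.
\end{lemma}

\begin{proof}
In the factor of index $v$, the elements $e,f,h$ are $p^{-n_v}\log(1+b_{v,i})$ for $i=1,2,3$. Put
$$\lambda_i=\val_t\log(1+b_{v,i})=\min_{a\ge0}\,(p^atw_i-a).$$
If $\frac1{p-1}<p^atw_i<\frac p{p-1}$, the term $b_{v,i}^{p^a}/p^a$ is the only term of minimal valuation in the logarithm.

Let $t=p^{-j}$. The condition holds with $a=j$ for all three indices, so $\lambda_i=w_i-j$. Then $\lambda_1+\lambda_2-2\lambda_3=\delta>0$, and $h^2$ is the dominant term of $C_v$.

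Let $t=p^{-j}/(p-1)$. The condition holds with $a=j+1$ for $i=1$ and with $a=j$ for $i=2$. We find
$$\lambda_1=\frac{1-p\delta}{p-1}-j,\qquad\lambda_2=\frac{1+2\delta}{p-1}-j,\qquad\lambda_3=\frac1{p-1}-j.$$
Now $\lambda_1+\lambda_2-2\lambda_3=-\frac{(p-2)\delta}{p-1}<0$. So $2ef+2fe$ is dominant, and its symbol is four times the product of the symbols of $e$ and $f$.
\end{proof}

\subsection{The dimension bound}

\begin{theorem}\label{casimir}
Let $J$ be a proper ideal of $E[T_1,\dots,T_d]$ whose quotient has Krull dimension $s$. Let $M$ be a finitely generated $\cO[[U^d]]$-module without $\varpi$-torsion. Suppose that $\phi(C_1,\dots,C_d)$ annihilates $M^\an$ for all $\phi\in J$. Then
$$\dim M/\varpi\le d+2s.$$
\end{theorem}

\begin{proof}
Fix a finite Gr\"obner basis of $J$ for the degree-lexicographic order. Let $W\subset\mathbb A^d_k$ be the zero set of its leading monomials. It is a union of coordinate subspaces of dimension at most $s$.

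Take $n_v=N^{d+1-v}$, and take $t$ as in Lemma \ref{symbols}. The value at $(C_v)_v$ of a term $aT^\beta$ has valuation
$$\val(a)-(2j-c)\sum_v\beta_v-2\sum_vn_v\beta_v.$$
Choose $N$ large, and then $j$ large. For each $\phi$ in the Gr\"obner basis, the leading term $aT^\beta$ is then the only term of minimal valuation. So the symbol of $\phi(C)$ is that of $C^\beta$, up to a unit.

The element $\phi(C)$ annihilates $D_t\otimes M=D_t\otimes_{D(H)}M^\an$, so its symbol annihilates the graded module. For $j$ large, Lemma \ref{graded} applies to both values of $t$. We conclude that the single module $\gr(M/\varpi)$ is annihilated by both
$$\prod_vX_{v,3}^{2p^j\beta_v}\qquad\text{and}\qquad\prod_v\big(X_{v,1}^{p^{j+1}}X_{v,2}^{p^j}\big)^{\beta_v}.$$
Its support is therefore contained in the set
$$\{(X_{v,3})_v\in W\}\times\{(X_{v,1}X_{v,2})_v\in W\}\subset\mathbb A^d\times\mathbb A^{2d}.$$
The first factor has dimension at most $s$, and the second at most $d+s$.
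\end{proof}

\begin{remark}
For $d=1$ and $s=0$ the support lies in $\{X_3=X_1X_2=0\}$. An ideal of the same shape, for the pro-$p$ Iwahori subgroup, plays a central role in \cite{BHHMS}.
\end{remark}

\bigskip

\section{The Iwasawa module associated with a family}

\subsection{The universal module at a place above $p$}

We recall the properties of Pa\v sk\=unas's projective envelope that we need. We keep only the action of $U$, which twisting does not change.

\begin{theorem}\label{paskunas}\textnormal{(\cite{Pa1}, \cite[Secs. 5 and 6]{Pa2})}
There is a compact $R_v[[U]]$-module $P_v$ with the following properties.
\begin{enumerate}
\item $P_v$ is pro-free over $R_v$. The quotient $P_v/\fm_{R_v}P_v$ is finitely generated over $k[[U]]$ and infinite-dimensional over $k$.
\item There is $y\in\fm_{R_v}$, acting injectively on $P_v$, such that $P_v/yP_v$ is a finitely generated projective $\cO[[U]]$-module.
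\item For $j\ge0$, the ring $R_v$ acts on $M_j=\Sym^j\cO^2\otimes_{\cO[[U]]}P_v$ through $R_v^{(j+1)}$.
\end{enumerate}
\end{theorem}

We let a generator of $\Z_p$ act on $P_v$ as $1+y$. By (2), $P_v$ is then a finitely generated projective $\cO[[\Z_p\times U]]$-module. We form $P_v^\an$ with respect to the group $\Z_p\times U$.

\begin{lemma}\label{support}
For every open subgroup $H_v\subset U$, the coinvariants $(P_v/\varpi)_{H_v}$ form a finitely generated $R_v$-module supported on $Y_v$.
\end{lemma}

\begin{proof}
The coinvariants are $k[H_v\backslash U]\otimes_{\cO[[U]]}P_v$. The irreducible constituents of $k[H_v\backslash U]$ are among the $\Sym^jk^2$ with $0\le j\le p-1$. The lemma follows from parts (1) and (3) of Theorem \ref{paskunas}.
\end{proof}

\subsection{Sen weights and Casimir operators}

\begin{lemma}\label{action}
Let $B$ be a power series ring over $\cO$ and $\Gamma$ a compact $p$-adic Lie group. Let $M$ be a compact $B[[\Gamma]]$-module that is finitely generated over $\cO[[\Gamma]]$. The action of $B$ on $M^\an$ extends uniquely to a continuous action of the ring of analytic functions on the open polydisc, and this action commutes with $D(\Gamma)$.
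\end{lemma}

\begin{proof}
We may suppose that $\Gamma$ is uniform. Then $M^\an$ is the projective limit of the Banach spaces $D_r(\Gamma)\otimes M$, where the $D_r(\Gamma)$ are the usual completions of $D(\Gamma)$ \cite{ST}. Let $x$ be one of the variables of $B$. A power of $x$ maps $M$ into $\fm_{\cO[[\Gamma]]}M$, so it is given on a set of generators by a matrix with entries in $\fm_{\cO[[\Gamma]]}$. These entries have norm less than $1$ in $D_r(\Gamma)$. Hence $x$ has spectral radius less than $1$ on $D_r(\Gamma)\otimes M$, and every series that converges on the open polydisc converges there in the operator norm.
\end{proof}

The next proposition is a special case of the results of \cite{DPS1}. We include the argument.

\begin{proposition}\label{sen}
The element $C$ acts on $P_v^\an$ as the function $\Delta_v$.
\end{proposition}

\begin{proof}
A vector $a\in\Sym^j\cO^2$ defines a map $x\mapsto a\otimes x$ from $P_v$ to $M_j$. It extends to a continuous map
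$$\pi_a\colon P_v^\an\to D(\Z_p)\otimes_{\cO[[\Z_p]]}M_j.$$
This map is $R_v$-linear, hence $\cO(\fX_v)$-linear, and $\pi_a\circ C=(j+1)^2\pi_a$. The function $\Delta_v-(j+1)^2$ vanishes at the points of $R_v^{(j+1)}$, so it lies in the ideal generated by $\ker(R_v\to R_v^{(j+1)})$. By Theorem \ref{paskunas}(3) it annihilates the target of $\pi_a$. Thus $\pi_a\circ(C-\Delta_v)=0$.

The matrix coefficients of the $\Sym^j$ span the polynomial functions on $U$. These are dense in the locally analytic functions, by Amice's theorem applied to $\Z_p^4\supset U$. Since $P_v^\an$ is a direct summand of a finite free $D(\Z_p\times U)$-module, the maps $\pi_a$ have no common kernel.
\end{proof}

\subsection{Proof of the main inequality}

\begin{theorem}\label{main}
Every family $A$ satisfies $\dim\fX_A\le2s(A)$.
\end{theorem}

\begin{proof}
Put $m=\dim\fX_A=\dim A-1$. Let $\fa$ be the kernel of $R_\loc\to A$, and put $A_0=R_\loc/\fa$. By Proposition \ref{finite}, $A$ is finite over $A_0$. So $\dim A_0=m+1$, the map $\Spec A\to\Spec A_0$ is surjective, and $\Spec A_0$ meets $Y$ only at the closed point. Define
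$$P=\widehat{\bigotimes}_{v\mid p}P_v,\qquad M=P/\fa P.$$
The module $M$ is pro-free over $A_0$, so it has no $\varpi$-torsion.

We first show that $M$ is finitely generated over $\cO[[U^d]]$. Let $H=\prod H_v$ be an open pro-$p$ subgroup of $U^d$. By Lemma \ref{support}, $(M/\varpi)_H$ is a finitely generated $R_\loc$-module supported on $Y\cap\Spec A_0$. It is therefore finite, and the topological form of Nakayama's lemma applies.

Next we bound the dimension of $M/\varpi$ from below. Choose a chain of primes $\fq_0\subsetneq\dots\subsetneq\fq_m$ of $A_0$ with $\varpi\in\fq_0$. Then $\fq_m$ is the maximal ideal. The module $M/\fq_iM$ is pro-free over the domain $A_0/\fq_i$, so an element of $\fq_{i+1}\smallsetminus\fq_i$ acts injectively on it. The cokernel surjects onto $M/\fq_{i+1}M$, whence
$$\dim M/\fq_iM\ge1+\dim M/\fq_{i+1}M.$$
The module $M/\fq_mM$ is the completed tensor product of the modules $P_v/\fm_{R_v}P_v$. Each of them has dimension at least $1$ by Theorem \ref{paskunas}(1). We conclude that
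\begin{equation}\label{below}
\dim M/\varpi\ge m+d.
\end{equation}

We now show that $C_v=\Delta_v$ on $M^\an$. Fix elements $x_{v'}\in P_{v'}$ for $v'\ne v$, and consider the map $P_v\to M$ given by tensoring with them. By the proof of Lemma \ref{action}, $y$ has spectral radius less than $1$ on each Banach completion of $M^\an$, so $D(\Z_p\times U)$ acts on $M^\an$. Our map therefore extends to a continuous map $P_v^\an\to M^\an$, which commutes with $C_v$ and with $\cO(\fX_v)$. By Proposition \ref{sen}, $C_v-\Delta_v$ annihilates every pure tensor. This operator is $D(U^d)$-linear and the pure tensors generate $M^\an$, so it is zero.

Finally, let $J$ be the ideal of polynomials $\phi$ such that $\phi((\Delta_v)_v)$ vanishes on $\fX_A$. Its quotient has dimension $s(A)$. For $\phi\in J$, the function $\phi((\Delta_v)_v)$ vanishes at every point of the generic fibre of $A_0$, so it lies in $\fa\,\cO(\fX_\loc)$. Hence $\phi((C_v)_v)$ annihilates $M^\an$. Theorem \ref{casimir} gives $\dim M/\varpi\le d+2s(A)$. Together with \eqref{below}, this proves that $m\le2s(A)$.
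\end{proof}

\begin{corollary}\label{independent}
A family with constant Sen weights is a point. On every irreducible component of $\fX$, the functions $\Delta_v$ have transcendence degree at least $d-r_2/2$. If $K$ has at most one complex place, they are algebraically independent on every component.
\end{corollary}

\begin{proof}
Combine Theorem \ref{main} with Lemma \ref{lower}.
\end{proof}

\bigskip

\section{Non-density of the classical points}

Fix an isomorphism $\overline\Q_p\cong\C$. It identifies the places $v\mid p$ with the embeddings $\tau\colon K\to\C$.

\begin{definition}
A point $x$ of $\fX$ is classical if a twist of $\rho_x$ is associated with a regular algebraic cuspidal automorphic representation of $\GL_2(\mathbb A_K)$. As in \cite{CM}, this includes the compatibility of weights: if the automorphic representation has weights $(k_\tau)_\tau$, then $\Delta_v(x)=(k_\tau-1)^2$ for the embedding $\tau$ corresponding to $v$.
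\end{definition}

\noindent Only the compatibility of weights is used below. In particular we do not need to know that Galois representations can be attached to automorphic forms over $K$. The following lemma is well known; see \cite{Pat}.

\begin{lemma}\label{parallel}
If $x$ is classical and $v,v'$ lie above the same place of $K^+$, then $\Delta_v(x)=\Delta_{v'}(x)$.
\end{lemma}

\begin{proof}
Let $c$ be complex conjugation. Clozel's purity lemma \cite[Lemme 4.9]{Cl} gives $k_{c\tau}=k_\tau$. By \cite[Th. 3.13]{Cl} the same holds for every $\mathrm{Aut}(\C)$-conjugate of the automorphic representation. So $\tau\mapsto k_\tau$ is invariant under the normal subgroup of $G_\Q$ generated by $c$. The orbits of this subgroup are the fibres of restriction to $K^+$.
\end{proof}

\begin{theorem}\label{nondense}
Let $A$ be a family such that the classical points are Zariski-dense in $\fX_A$. Then
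$$\dim\fX_A\le2[K^+:\Q].$$
If $K$ is not totally real, the classical points of each irreducible component of $\fX$ lie in a proper closed analytic subspace of that component.
\end{theorem}

\begin{proof}
The equalities of Lemma \ref{parallel} define a closed analytic subspace of $\fX$, so they hold on all of $\fX_A$. Hence $s(A)\le[K^+:\Q]$, and the inequality follows from Theorem \ref{main}. If $K\ne K^+$, then $2[K^+:\Q]\le d<2d-r_2$. By Lemma \ref{lower}, $\fX_A$ is not an irreducible component.
\end{proof}

\begin{remark}\label{sharp}
Suppose that $K^+=\Q$ and that $\rb$ is the restriction of an odd representation of $G_\Q$ satisfying \textnormal{(dens)}. For $S$ large enough, restriction to $G_K$ gives a two-dimensional family with dense classical points, on which all the $\Delta_v$ are equal. For this family the inequalities of Theorems \ref{main} and \ref{nondense} are equalities.
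\end{remark}

\begin{remark}
In Theorem \ref{main} it is essential that $\fX_A$ is cut out by elements of $R$, and not merely by analytic functions. If $K$ is imaginary quadratic, every nonempty fibre of $(\Delta_v,\Delta_{\bar v})$ is a closed analytic subspace of $\fX$ of positive dimension. By Corollary \ref{independent}, no such fibre contains a family of positive dimension.
\end{remark}

\end{document}
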